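\documentclass[letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb}

\title{Convex bodies resilient to floating}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sbs}{\subset}
\newcommand{\ep}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Lip}{\mathrm{Lip}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observ}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}
\maketitle

\begin{abstract}
The \emph{floating body} of a convex body in $\R^n$ is what remains when every cap holding a fraction $\delta$ of the volume is cut away. The homothety conjecture of Sch\"utt and Werner says that only an ellipsoid can be homothetic to one of its floating bodies. We prove the conjecture for all $\delta$ below a threshold depending on $n$ alone, even with affine equivalence in place of homothety. We also show that without a restriction on $\delta$ it is false in every dimension $n\geq 2$.
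\end{abstract}

\section{Introduction}

Let $K\sbs\R^n$, $n\geq2$, be a convex body (compact, with nonempty interior) of volume $\abs K$. For $0<v<\abs K$ and a unit vector $u$, let $q(u)$ be the level at which the cap $K\cap\{\ip xu\geq q(u)\}$ has volume $v$. Removing all of these caps leaves the (convex) \emph{floating body}
\begin{equation}
K_v=\bigcap_{u\in S^{n-1}}\{x:\ip xu\leq q(u)\}.\label{e.float}
\end{equation}
We usually measure the caps relative to $K$, and write $F_\delta(K)=K_{\delta\abs K}$ for $0<\delta<\frac12$. If $\delta<1/e$, this is again a convex body, since by Gr\"unbaum's inequality the centroid of $K$ is an interior point.

The operation goes back to Dupin's work on the stability of ships. In the form (\ref{e.float}) it is due to B\'ar\'any and Larman \cite{BL} and to Sch\"utt and Werner \cite{SW90}, who used it to study random polytopes and affine surface area. In image processing it is known as \emph{affine erosion} \cite{Moisan,Cao}. Pegden \cite{Pegden} determined which sets are similar to their ordinary erosion, and called them resilient. Here is the corresponding question for floating: \textbf{for which $K$ and $\delta$ is $F_\delta(K)$ the image of $K$ under an invertible affine map?} Borrowing the term, we call such a body \emph{$\delta$-resilient}.

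A ball is $\delta$-resilient for every $\delta$, and hence so is any ellipsoid. A polytope never is, because floating bodies are strictly convex \cite{SW94}. The \emph{homothety conjecture}, which originates with Sch\"utt and Werner \cite{SW94}, is that $K$ must be an ellipsoid if $F_\delta(K)$ is homothetic to $K$ for some $\delta$. They proved this when there are homotheties, with a common center, for a sequence of values $\delta\to0$. Stancu \cite{Stancu}, for smooth bodies, and Werner and Ye \cite{WY}, in general, showed that one value $\delta<\delta(K)$ is enough. These thresholds depend on the unknown body, so they do not decide the question for any given $\delta$. In the plane, Alfonseca, Nazarov, Ryabogin, Stancu and Yaskin \cite{ANRSY} recently proved the conjecture for centrally symmetric bodies close to the disk, and found nonsymmetric counterexamples.

We show that in every dimension the answer depends on how deep the cuts are.

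\begin{theorem}\label{t.shallow}
For every $n\geq2$ there is a $\delta_n>0$ such that, for each $0<\delta\leq\delta_n$, the only $\delta$-resilient convex bodies in $\R^n$ are the ellipsoids.
\end{theorem}

\begin{theorem}\label{t.deep}
For every $n\geq2$ there are convex bodies $K\sbs\R^n$, arbitrarily close to the unit ball, which are not ellipsoids and satisfy $F_\delta(K)=cK$ for some $0<\delta<\frac12$ and $0<c<1$.
\end{theorem}

\noindent Theorem \ref{t.shallow} assumes neither smoothness nor symmetry. To our knowledge it is new even for homotheties in the plane, and Theorem \ref{t.deep} is new for all $n\geq3$.

Our starting point for Theorem \ref{t.shallow} is the idea behind Pegden's characterization. Erosion commutes with similarities, so a set which keeps its shape under one erosion keeps it under a whole sequence of them, and any measure of shape which is changed by a long erosion is an obstruction to resilience. In our setting $F_\delta(\sigma(K))=\sigma(F_\delta(K))$ for every invertible affine map $\sigma$, and induction gives:

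\begin{observ}\label{o.iterate}
If $F_\delta(K)=\sigma(K)$, then $F_\delta^k(K)=\sigma^k(K)$ for all $k\geq1$.\qed
\end{observ}

To measure shape, let $B$ be the unit ball, and let $d(K)$ be the least $\ep\geq 0$ such that $B\sbs\sigma(K)\sbs(1+\ep)B$ for some affine map $\sigma$. This quantity is affinely invariant, is continuous in the Hausdorff metric, and vanishes exactly on ellipsoids. By John's theorem it is at most $n-1$. If $K$ is $\delta$-resilient then $d(F_\delta^k(K))$ does not depend on $k$, so Theorem \ref{t.shallow} is a consequence of the following.

\begin{theorem}\label{t.attract}
There are $\delta_n>0$ and $C$, depending only on $n$, such that
\[
d(F_\delta^k(K))\leq C\exp\bigl(-k\,\delta^{2/(n+1)}/C\bigr)\,d(K)
\]
for all convex bodies $K\sbs\R^n$, all $0<\delta\leq\delta_n$ and all $k\geq0$.
\end{theorem}

\noindent\textbf{Proof idea:} Many shallow cuts approximate the affine normal flow, which by a theorem of Andrews brings every convex body close to an ellipsoid. This is Section \ref{s.general}. It cannot be the whole argument, since $d(K)$ may be far smaller than the error of the approximation. We need a contraction near the ball, in a neighborhood which does not shrink with $\delta$, and such a neighborhood contains bodies whose small caps look nothing like spherical ones. In Section \ref{s.round} we get around this by trapping $F_\delta$ between two linear inequalities. One bounds the support function from above, the other bounds the radial function from below, and both involve the same averaging operator. Under iteration the two functions are forced together, and the evolution becomes a heat equation on the sphere.

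\vspace{1ex}

For deep cuts the averaging operator amplifies certain harmonics of odd degree. In Section \ref{s.deep} we use them to prove Theorem \ref{t.deep}.

We refer to \cite{Schneider} for standard facts on convex bodies, and to \cite{AAR} for spherical harmonics and Gegenbauer polynomials. Unless stated otherwise, $C$ denotes a constant depending only on $n$, which may change from line to line.

\section{The nearly round case}\label{s.round}

Define $c$ and $\tau$ by
\[
F_\delta(B)=cB,\qquad \tau=1-c.
\]
Thus $\tau$ is the height of the caps cut from $B$, and it is comparable to $\delta^{2/(n+1)}$. This section is devoted to the following theorem.

\begin{theorem}\label{t.local}
There are $T,\ep_0,\delta_0>0$, depending only on $n$, with the following property. If $\delta\leq\delta_0$, $d(K)\leq\ep_0$ and $k=\lceil T/\tau\rceil$, then $d(F_\delta^k(K))\leq\frac12d(K)$, and $d(F_\delta^i(K))\leq C\,d(K)$ for $0\leq i\leq k$.
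\end{theorem}

\noindent The plan of comparing a small perturbation with a solution of the linearized problem by compactness is familiar from regularity theory; see Savin \cite{Savin}. The ball was shown to be a local attractor for another operator, the intersection body, in \cite{FNRZ}. The particular difficulty here is that $\ep_0$ must not depend on $\delta$.

\subsection{Averaging over caps}

Let $\Sigma_u=\{\omega\in S^{n-1}:\ip\omega u\geq c\}$. The cap $B\cap\{\ip xu\geq c\}$ has volume $v_0=\delta\abs B$, and is bounded by $\Sigma_u$ and a flat disk, whose area we call $A$. With $d\omega$ denoting surface measure, set
\[
L\phi(u)=\frac1{cA}\int_{\Sigma_u}\phi(\omega)\,d\omega,\qquad \mu=L1.
\]
The operator $L$ preserves inequalities between functions. The cone from the origin over the disk has volume $cA/n$, and together with the cap it forms the sector over $\Sigma_u$. Therefore
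\begin{equation}
\int_{\Sigma_u}\frac{c^n}{\ip\omega u^n}\,d\omega=cA,\qquad nv_0=(\mu-1)cA.\label{e.cone}
\end{equation}
As $\tau\to0$ we have $v_0\sim\frac2{n+1}\tau A$, and so $\mu-1\sim\frac{2n}{n+1}\tau$.

Let $Q_j$ be the Gegenbauer polynomial of degree $j$ and index $n/2$, normalized by $Q_j(1)=1$. It satisfies
\begin{equation}
(1-t^2)Q_j''-(n+1)tQ_j'+\Lambda_jQ_j=0,\qquad \Lambda_j=j(j+n).\label{e.ode}
\end{equation}
In particular $Q_j'(1)=\Lambda_j/(n+1)$. The polynomial $Q_j$ and each of its derivatives attain their maximum modulus on $[-1,1]$ at $1$.

\begin{observ}\label{o.eigen}
On spherical harmonics of degree $l$, the operator $L$ is multiplication by $\lambda_l$, where $\lambda_0=\mu$ and $\lambda_l=Q_{l-1}(c)/c$ for $l\geq1$.
\end{observ}
\begin{proof}
Let $P_l$ be the zonal polynomial of degree $l$ for $S^{n-1}$, with $P_l(1)=1$. By the Funk--Hecke formula, $L$ acts by a scalar $\lambda_l$, equal to $\int_c^1P_l(t)(1-t^2)^{(n-3)/2}dt$ times a factor independent of $l$. For $l\geq1$ we have $P_l'=\frac{l(l+n-2)}{n-1}Q_{l-1}$ and
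\[
\bigl((1-t^2)^{(n-1)/2}P_l'\bigr)'=-l(l+n-2)(1-t^2)^{(n-3)/2}P_l.
\]
Integrating gives $\lambda_l=\lambda_1Q_{l-1}(c)$. Finally $\lambda_1=1/c$, since $\int_{\Sigma_u}\ip\omega u\,d\omega=A$.
\end{proof}

It follows that for each fixed $l\geq0$, as $\tau\to0$,
\begin{equation}
\lambda_l=1-\gamma_l\tau+o(\tau),\qquad\text{where }\gamma_l=\frac{(l-2)(l+n)}{n+1}.\label{e.gamma}
\end{equation}
So the harmonics of degree at least $3$ are damped. Those of lower degree correspond to affine images of the ball.

We need a version of this which treats all degrees at once. Let $N_l$ be the dimension of the space of harmonics of degree $l$, and $\Pi_l$ the orthogonal projection onto it. We take $\norm\cdot_1$ with respect to the uniform probability measure on the sphere. The kernel of $\Pi_l$ is then bounded by $N_l$, so
\begin{equation}
\norm{\Pi_l\phi}_\infty\leq N_l\norm\phi_1.\label{e.proj}
\end{equation}

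\begin{lemma}\label{l.heat}
If $\tau\to0$ and the integers $m$ satisfy $m\tau\to t>0$, then
\[
\sum_{l\geq0}N_l\,\bigl|\lambda_l^m-e^{-\gamma_lt}\bigr|\to0.
\]
\end{lemma}
\begin{proof}
For $j\geq1$ we use Sonin's function $W_j$, whose derivative is computed from (\ref{e.ode}):
\begin{equation}
W_j(x)=Q_j(x)^2+\frac{1-x^2}{\Lambda_j}Q_j'(x)^2,\qquad W_j'(x)=\frac{2nx}{\Lambda_j}Q_j'(x)^2.\label{e.sonin}
\end{equation}
Differentiating (\ref{e.ode}) gives $Q_j''(1)=\frac{\Lambda_j-n-1}{n+3}Q_j'(1)\leq\frac12\Lambda_jQ_j'(1)$. Hence $Q_j'\geq\frac12Q_j'(1)$ on $[1-1/\Lambda_j,1]$. On this interval $x\geq\frac12$, so $W_j'\geq a\Lambda_j$ with $a=n/(4(n+1)^2)$. Since $W_j$ increases on $[0,1]$ and $W_j(1)=1$, we get
\[
Q_j(c)^2\leq W_j(c)\leq1-a\min(1,\Lambda_j\tau).
\]

Each term of the sum tends to $0$ by (\ref{e.gamma}), so it suffices to bound the tails of $\sum N_l\abs{\lambda_l}^m$. Note that $c^{-m}$ stays bounded. If $\Lambda_{l-1}\tau\leq1$, then $\abs{\lambda_l}^m\leq c^{-m}e^{-a\Lambda_{l-1}m\tau/2}$. These terms have a summable majorant, because $N_l$ grows polynomially. The remaining terms add up to at most
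\[
c^{-m}(1-a)^{(m-2)/2}\sum_lN_l\lambda_l^2.
\]
The last sum is the squared Hilbert--Schmidt norm of $L$. It equals $\mu^2$ divided by the normalized measure of $\Sigma_u$, which makes it $O(\tau^{-(n-1)/2})$. Since $m\sim t/\tau$, the product tends to $0$.
\end{proof}

\subsection{Two linear inequalities}

Call $K$ \emph{$\ep$-round} if $(1-\ep)B\sbs K\sbs(1+\ep)B$. In this subsection $\ep$ and $\tau$ are smaller than a suitable constant depending on $n$. We write $h$ for the support function of $K$ and $\rho$ for its radial function. Always $\rho\leq h$, but the difference can be of order $\ep$ on most of the sphere, as it is for a fine polytope approximating $B$. The next definition measures this kind of roughness.

\begin{definition}
The \emph{defect} $D_K(\theta)$ of $K$ in the direction $\theta\in S^{n-1}$ is the maximum of $h(\theta)-h(u)$ over the outer unit normals $u$ of $K$ at $\rho(\theta)\theta$.
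\end{definition}

If such a normal makes the angle $\alpha$ with $\theta$, then $h(u)=\rho(\theta)\cos\alpha$, and so
\[
h(\theta)-h(u)=\bigl(h(\theta)-\rho(\theta)\bigr)+\rho(\theta)(1-\cos\alpha).
\]
Both terms are nonnegative. For an $\ep$-round body also $\cos\alpha\geq1-2\ep$, and we obtain:

\begin{observ}\label{o.defect}
If $K$ is $\ep$-round, then $0\leq h-\rho\leq D_K\leq2\ep$. For $\theta,u,\alpha$ as above, $\abs{u-\theta}\leq2\sqrt\ep$ and $\tan^2\alpha\leq CD_K(\theta)$.\qed
\end{observ}

We record the deviation of $K$ from the ball in two ways, as
\[
f_K=h-1\qquad\text{and}\qquad g_K=(\rho^n-1)/n.
\]
Since $\rho-1\leq g_K\leq\rho-1+C\ep^2$, Observation \ref{o.defect} gives
\begin{equation}
f_K-D_K\leq g_K\leq f_K+C\ep^2.\label{e.fg}
\end{equation}

\begin{lemma}\label{l.step}
Let $K$ be $\ep$-round. Put $K'=c^{-1}F_\delta(K)$, $r=(\abs K/\abs B)^{1/n}$ and $b=(\mu-1)(r-1)$. Then $K'$ is $(1+C_0\tau)\ep$-round, where $C_0$ depends only on $n$, and
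\begin{align}
f_{K'}&\leq Lf_K-b,\label{e.upper}\\
g_{K'}&\geq Lg_K-b-C\tau\,(D_{K'}+\ep^2).\label{e.lower}
\end{align}
\end{lemma}

\noindent The factor $\tau$ in the error term is essential, since we will apply the lemma about $1/\tau$ times.

\begin{proof}
The caps cut from $K$ have volume $v=r^nv_0$. Fix $u$, and let $Y=K\cap\{\ip xu\geq q(u)\}$ and $Z=B\cap\{\ip xu\geq c\}$. Minkowski's first inequality says that the integral of the support function $h_Y$ against the surface area measure of $Z$ is at least $n\abs Z^{(n-1)/n}\abs Y^{1/n}=nv_0r$. This measure consists of $d\omega$ on $\Sigma_u$ and an atom of mass $A$ at $-u$. As $h_Y\leq h$ and $h_Y(-u)=-q(u)$, we get
\[
nv_0r\leq cA\,Lh(u)-Aq(u).
\]
By (\ref{e.cone}), $h_{K'}(u)\leq q(u)/c\leq Lh(u)-(\mu-1)r$. This is (\ref{e.upper}).

Since $\abs{r-1}\leq\ep$, it follows that $f_{K'}\leq(2\mu-1)\ep\leq(1+C\tau)\ep$. For the inner inclusion, let $\eta=\bigl(\frac{1+\ep}{1-\ep}\bigr)^n$. The volume of a cap of $B$ is a convex function of its height in $[0,1]$ and vanishes at $0$. So a cap of volume $v/(1-\ep)^n\leq\eta v_0$ has height at most $\eta\tau$. Therefore
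\[
K_v\supset((1-\ep)B)_v\supset(1-\ep)(1-\eta\tau)B\supset c\,(1-\ep-C\tau\ep)B,
\]
which proves the claim about roundness.

For (\ref{e.lower}), fix $\theta$ and write $\rho'=\rho_{K'}(\theta)$. The function $q$ is continuous, so the boundary point $c\rho'\theta$ of $K_v$ lies on one of the cutting hyperplanes $\ip xu=q(u)$. Then $u$ is an outer normal of $K'$ at $\rho'\theta$. Write $u=\ip u\theta(\theta+p)$ with $p\perp\theta$. By Observation \ref{o.defect}, $\abs p^2\leq CD_{K'}(\theta)$. For $\omega\in\Sigma_\theta$, the ray in the direction $\omega$ meets the hyperplane at distance
\[
\ell(\omega)=\frac{c\rho'}{\ip\omega\theta(1+y)}\quad\text{from the origin, where}\quad y=\frac{\ip\omega p}{\ip\omega\theta}.
\]
Here $y^2\leq C\tau\abs p^2$ is small, so $(1+y)^{-n}\leq1-ny+C\tau\abs p^2$. The term $y$ changes sign under reflection in the axis of $\Sigma_\theta$, and drops out when we integrate. By (\ref{e.cone}),
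\[
\int_{\Sigma_\theta}\ell^n\,d\omega\leq cA\,(\rho')^n\bigl(1+C\tau D_{K'}(\theta)\bigr).
\]
The cap cut off by the hyperplane contains every point $s\omega$ with $\omega\in\Sigma_\theta$ and $\ell(\omega)\leq s\leq\rho(\omega)$. Hence $nv\geq\int_{\Sigma_\theta}(\rho^n-\ell^n)\,d\omega$. Dividing by $cA$ gives
\[
(\rho')^n\geq L(\rho^n)(\theta)-(\mu-1)r^n-C\tau D_{K'}(\theta).
\]
Since $(r^n-1)/n\leq r-1+C\ep^2$ and $\mu-1\leq C\tau$, this implies (\ref{e.lower}).
\end{proof}

To make use of (\ref{e.lower}) we must show that the defect is usually much smaller than $\ep$. By convexity, it is enough to approximate $f_K$ in the mean by a slowly varying function.

\begin{lemma}\label{l.defect}
If $K$ is $\ep$-round, $\psi$ is a Lipschitz function on the sphere and $0<\beta\leq1$, then
\[
\norm{D_K}_1\leq C\bigl(\beta\ep+\beta^{1-n}\norm{f_K-\psi}_1+\sqrt\ep\,\Lip(\psi)\bigr).
\]
\end{lemma}
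\begin{proof}
If $x\in K$ and $\ip xu=h(u)$, then $\abs{x-h(u)u}^2=\abs x^2-h(u)^2\leq4\ep$. So for any unit vector $u'$,
\[
h(u)-h(u')\leq\ip x{u-u'}\leq2\sqrt\ep\,\abs{u-u'}+\abs{u-u'}^2.
\]
Thus $\abs{f_K(u)-f_K(u')}\leq3\beta\ep$ whenever $\abs{u-u'}\leq\beta\sqrt\ep$. Let $R(\theta)$ be the mean of $\abs{f_K-\psi}$ over the points of the sphere within distance $3\sqrt\ep$ of $\theta$. If $\abs{u-\theta}\leq2\sqrt\ep$, then averaging over $u'$ gives
\[
\abs{f_K(u)-\psi(\theta)}\leq3\beta\ep+C\beta^{1-n}R(\theta)+3\sqrt\ep\,\Lip(\psi).
\]
By Observation \ref{o.defect}, $D_K(\theta)$ is at most twice the right side. Now integrate, using $\norm R_1=\norm{f_K-\psi}_1$.
\end{proof}

\subsubsection*{Proof of Theorem \ref{t.local}}

As $\gamma_l>0$ for $l\geq3$, we can fix $T\geq2$ so large that
\begin{equation}
e^{C_0}\sum_{l\geq3}N_le^{-\gamma_l(T-1)}<\tfrac16.\label{e.T}
\end{equation}
Let $\ep=d(K)$, which we may assume is positive, and apply an affine map to make $K$ $\ep$-round. Put $K^i=c^{-i}F_\delta^i(K)$. If $\ep$ and $\tau$ are small enough, Lemma \ref{l.step} shows that $K^i$ is $e^{C_0i\tau}\ep$-round for $0\leq i\leq k$. This gives the second assertion of the theorem.

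If the first assertion fails for all choices of $\ep_0$ and $\delta_0$, there is a sequence of counterexamples along which $\ep\to0$ and $\tau\to0$. No relation between the two rates is assumed. The notation $o(\cdot)$ refers to this sequence, and the constants in $O(\cdot)$ depend only on $n$ (through $T$ as well). Write $f_i,g_i,D_i,b_i$ for the quantities attached to $K^i$. The functions $f_i,g_i,D_i$ are $O(\ep)$, the numbers $b_i$ are $O(\tau\ep)$, and $\mu^k=O(1)$.

We first show that the defects are small on average:
\begin{equation}
\tau\sum_{i=0}^k\norm{D_i}_1=o(\ep).\label{e.small}
\end{equation}
Fix $0<s<\frac12$ and let $m=\lceil s/\tau\rceil$, so that eventually $m\tau\leq2s$. For $m\leq i\leq k$, iterating (\ref{e.upper}) gives $f_i\leq L^mf_{i-m}+O(s\ep)$. Let $\bar f_i$ be the mean of $f_i$. The mean of $L^mf_{i-m}$ is $\mu^m\bar f_{i-m}=\bar f_{i-m}+O(s\ep)$. Since the norm of a nonnegative function is its mean, the one-sided bound implies
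\[
\norm{f_i-L^mf_{i-m}}_1\leq\bar f_{i-m}-\bar f_i+O(s\ep).
\]
Let $\psi_i=\sum_{l\leq J}\Pi_lL^mf_{i-m}$. By Lemma \ref{l.heat} and (\ref{e.proj}), we can choose $J=J(s)$ so that eventually $\norm{L^mf_{i-m}-\psi_i}_\infty\leq s\ep$ for all these $i$. When we sum over $i$, all but $2m$ of the terms $\bar f_i$ cancel, and therefore
\[
\tau\sum_{i=m}^k\norm{f_i-\psi_i}_1=O(s\ep).
\]
The functions $\psi_i/\ep$ form a bounded subset of a fixed finite-dimensional space, so $\sqrt\ep\,\Lip(\psi_i)=o(\ep)$ uniformly in $i$. Apply Lemma \ref{l.defect} with $\beta=s^{1/n}$ for $i\geq m$, and use $D_i=O(\ep)$ for $i<m$. The left side of (\ref{e.small}) is then at most $O(s^{1/n}\ep)+o(\ep)$. Since $s$ was arbitrary, (\ref{e.small}) follows.

Next we show that the evolution is linear up to an error $o(\ep)$. By (\ref{e.small}), there is an index $j\leq1/\tau$ with $\norm{D_j}_1=o(\ep)$. Set
\[
\psi=L^{k-j}f_j-\sum_{i=j}^{k-1}\mu^{k-1-i}b_i,
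\]
and note that $\psi=O(\ep)$. Iterate (\ref{e.upper}) and (\ref{e.lower}) from $j$ to $k$, using (\ref{e.fg}) at both ends. This gives
\begin{equation}
\psi\;\geq\;f_k\;\geq\;\psi-L^{k-j}D_j-C\tau\sum_{i=j+1}^kL^{k-i}D_i-O(\ep^2).\label{e.trap}
\end{equation}
Take $s$ and $m$ as before. The terms of the sum with $k-i<m$ contribute $O(s\ep)$ in total. If $k-i\geq m$, then by (\ref{e.proj}),
\[
\norm{L^{k-i}D_i}_\infty\leq\mu^k\norm{L^mD_i}_\infty\leq\mu^k\Bigl(\sum_lN_l\abs{\lambda_l}^m\Bigr)\norm{D_i}_1,
\]
and for fixed $s$ the sum in parentheses stays bounded by Lemma \ref{l.heat}. By (\ref{e.small}), these terms contribute $o(\ep)$. So does $L^{k-j}D_j$, since $k-j\geq1/\tau\geq m$. Again $s$ is arbitrary, so (\ref{e.trap}) gives $\norm{f_k-\psi}_\infty=o(\ep)$.

It remains to find the ellipsoid. Pass to a subsequence along which $(k-j)\tau$ converges; the limit is at least $T-1$. We have $\norm{f_j}_1\leq e^{C_0}\ep$, so Lemma \ref{l.heat}, (\ref{e.proj}) and (\ref{e.T}) give
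\[
\limsup\frac1\ep\Bigl\lVert\sum_{l\geq3}\Pi_l\psi\Bigr\rVert_\infty<\frac16.
\]
The rest of $\psi$ has the form $\ip zu+\ip{Mu}u$, where the vector $z$ and the symmetric matrix $M$ are $O(\ep)$. The ellipsoid $E=z+(I+M)B$ has support function $1+\ip zu+\ip{Mu}u+O(\ep^2)$. Eventually, then, the support functions of $K^k$ and $E$ differ by at most $\ep/6$. Since $E$ tends to $B$, the body $K^k$ lies between the dilates of $E$ about $z$ by factors $1\pm(\frac16+o(1))\ep$. Thus $d(K^k)\leq(\frac13+o(1))\ep$, a contradiction.\qed

\section{The general case}\label{s.general}

We now show that shallow cuts bring every convex body into the range of Theorem \ref{t.local}. We use the following result on the affine normal flow. Here $\kappa(u)$ is the Gauss curvature at the boundary point with outer normal $u$.

\begin{theorem}[Andrews \cite{A96,A00}]\label{t.andrews}
For every convex body $K\sbs\R^n$ there is a family of convex bodies $K(t)$, $0<t<t_K$, with smooth boundaries of positive Gauss curvature, whose support function is smooth on $S^{n-1}\times(0,t_K)$ and satisfies $\partial_th=-\kappa^{1/(n+1)}$. As $t\to0$, $K(t)$ tends to $K$ in the Hausdorff metric. As $t\to t_K$ it shrinks to a point, and when rescaled about this point to have constant volume, it converges to an ellipsoid.
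\end{theorem}

In the plane, the convergence of iterated affine erosions to this flow is due to Moisan and Cao \cite{Moisan,Cao}. We only need a consequence of such a convergence, which follows in any dimension from the usual barrier argument for monotone schemes.

\begin{lemma}\label{l.global}
For every $\ep>0$ there are $T_1,\delta_1>0$, depending on $n$ and $\ep$, such that for every convex body $K$ and every $\delta\leq\delta_1$ we have $d(F_\delta^i(K))<\ep$ for some $i\leq T_1/\tau$.
\end{lemma}
\begin{proof}
Otherwise there are bodies $X_j$ and numbers $\delta_j\to0$ such that the iterates $X_j^i=F_{\delta_j}^i(X_j)$ satisfy $d(X_j^i)\geq\ep$ for all $i\leq j/\tau_j$. By John's theorem and Blaschke's selection theorem, we may assume that $B\sbs X_j\sbs nB$ and that $X_j$ converges to a convex body $K$. Take $K(t)$ from Theorem \ref{t.andrews}, and choose $t^*<t_K$ with $d(K(t^*))<\ep$.

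For $\xi$ near $1$ and small $t_0>0$, consider the bodies
\[
U_\xi(t)=\xi\,K(t_0+\xi^{-2}t),\qquad 0\leq t\leq t^*+t_0.
\]
Choose first $\xi>1$ close to $1$, and then $t_0$ small, so that two things hold. First, $U_{1/\xi}(0)\sbs X_j\sbs U_\xi(0)$ for all large $j$. Second, for $t^*\leq t\leq t^*+t_0$, every convex body between $U_{1/\xi}(t)$ and $U_\xi(t)$ has $d<\ep$. The second is possible because these bodies are all close to $K(t^*)$.

Dilation by $\xi$ multiplies Gauss curvature by $\xi^{1-n}$. In terms of its own support function and curvature, $U_\xi$ therefore satisfies
\[
\partial_th=-\xi^{-2/(n+1)}\kappa^{1/(n+1)}.
\]
So it moves strictly slower than the flow, and $U_{1/\xi}$ moves strictly faster. Let $s(v)$ be the height of a cap of $B$ of volume $v$. Comparison with the osculating paraboloid shows that a cap of volume $v$ and normal $u$, cut from $U_\xi(t)$ or $U_{1/\xi}(t)$, has height $(1+o(1))\kappa(u)^{1/(n+1)}s(v)$ as $v\to0$. This is uniform in $u$ and $t$, since the bodies form a compact smooth family with positive curvature. For all sufficiently small $v$ and all $t\leq t^*$, line (\ref{e.float}) now gives
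\[
(U_\xi(t))_v\sbs U_\xi(t+s(v)),\qquad (U_{1/\xi}(t))_v\supset U_{1/\xi}(t+s(v)).
\]

Fix a large $j$, and put $S_i=\sum_{l<i}s(\delta_j\abs{X_j^l})$. Every summand is less than $t_0$. For fixed $v$ the map $X\mapsto X_v$ preserves inclusions, so by induction
\[
U_{1/\xi}(S_i)\sbs X_j^i\sbs U_\xi(S_i)
\]
up to and including the first $i$ with $S_i\geq t^*$. The left inclusion bounds the volumes $\abs{X_j^i}$ from below. Each summand is thus at least $\tau_j/C'$, with $C'$ independent of $j$, and this first $i$ is at most $C't^*/\tau_j+1$. For it we have $d(X_j^i)<\ep$, which is a contradiction when $j$ is large.
\end{proof}

\subsubsection*{Proof of Theorems \ref{t.attract} and \ref{t.shallow}}

Apply Lemma \ref{l.global} with $\ep=\ep_0$, and let $\delta_n=\min(\delta_0,\delta_1,\frac13)$. If $d(K)\leq\ep_0$, repeated use of Theorem \ref{t.local} gives
\[
d(F_\delta^k(K))\leq C\,2^{-k\tau/(T+1)}d(K)\qquad\text{for all }k\geq0.
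\]
If $d(K)>\ep_0$, this estimate can be applied after at most $T_1/\tau$ steps, and until then $d(F_\delta^k(K))\leq n\leq(n/\ep_0)d(K)$. So it holds for every $K$ with a larger $C$. This proves Theorem \ref{t.attract}. If $K$ is $\delta$-resilient, Observation \ref{o.iterate} gives $d(K)=d(F_\delta^k(K))\to0$, so $K$ is an ellipsoid.\qed

\section{The case of deep cuts}\label{s.deep}

When $\delta$ is near $\frac12$, the number $c$ is small, and $\lambda_l=Q_{l-1}(c)/c$ can exceed $1$ for some $l\geq3$. We look for resilient bodies which branch off from the ball where an eigenvalue passes through $1$. Perturbing the disk is also how the planar examples of \cite{ANRSY} arise.

There is an obstacle: $\lambda_2=1$ for every $c$, because all ellipsoids are resilient. We remove the harmonics of degrees $1$ and $2$ by imposing a symmetry.

\subsection{Finding an unstable harmonic}

For $n\geq3$, let $\Gamma$ be the symmetry group of a regular simplex centered at the origin. For $n=2$, let it be that of a regular pentagon. Let $e_l$ be the dimension of the space of $\Gamma$-invariant harmonics of degree $l$.

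For the pentagon, $e_l$ is $1$ if $5$ divides $l$ and $0$ otherwise. For the simplex, the invariant polynomials are freely generated by power sums of degrees $2,\dots,n+1$, so $\sum e_lt^l=\prod_{i=3}^{n+1}(1-t^i)^{-1}$. In all cases $e_0=1$ and $e_1=e_2=0$. Moreover $e_5=1$ if $n\neq3$, while $e_5=0$ and $e_9=1$ if $n=3$.

Harmonics of even degree at least $4$ are always damped:

\begin{observ}\label{o.even}
If $l\geq4$ is even, then $\abs{\lambda_l}<1$ for all $0<c<1$.
\end{observ}
\begin{proof}
Write $c=\cos\alpha$. For $n=2$ we have $\lambda_l=2\sin(l\alpha)/(l\sin2\alpha)$, and the claim follows from $\abs{\sin mx}<m\abs{\sin x}$ for $m\geq2$ and $0<x<\pi$. For $n>2$, Gegenbauer's connection formula \cite[\S7.1]{AAR} expresses $Q_{l-1}$ as a convex combination of the polynomials $Q_{l-1},Q_{l-3},\dots,Q_1$ belonging to $n=2$, with positive weight on the first.
\end{proof}

\begin{lemma}\label{l.cross}
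There are $0<c_1<c_2<1$ with the following property. Among the degrees $l\geq1$ with $e_l>0$, all have $\lambda_l<1$ when $c=c_2$. When $c=c_1$, all but one have $\lambda_l<1$, and the exception has $\lambda_l>1$ and $e_l=1$.
\end{lemma}
\begin{proof}
By Observation \ref{o.even}, we need only compare $Q_j(c)$ with $c$ for even $j=l-1\geq2$. We have $Q_2(c)=((n+2)c^2-1)/(n+1)<c$ for $0<c<1$, so let $j\geq4$. Then $Q_j'(0)=0$ and
\[
Q_j(0)=(-1)^{j/2}z_j,\qquad z_j=\prod_{i=1}^{j/2}\frac{2i-1}{n+2i-1},
\]
and $z_j$ decreases with $j$. We use two estimates:
\begin{align}
\abs{Q_j(c)}&\leq z_j(1-c^2)^{-n/2}\leq\frac{z_j}{1-nc^2/2}&&\text{if }nc^2<2,\label{e.Qup}\\
Q_j(c)/Q_j(0)&\geq1-\Lambda_jc^2/2&&\text{if }\Lambda_jc^2\leq2.\label{e.Qlow}
\end{align}
For the first, (\ref{e.sonin}) gives $W_j'(x)\leq2nxW_j(x)/(1-x^2)$, which we integrate from $W_j(0)=z_j^2$. For the second, (\ref{e.ode}) shows that the coefficients of $Q_j$ satisfy $a_{i+2}=-\frac{\Lambda_j-\Lambda_i}{(i+1)(i+2)}a_i$, so its terms alternate in sign and decrease in size.

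Let $c_2=2z_4=6/((n+1)(n+3))$. Then $nc_2^2/2<\frac12$, and (\ref{e.Qup}) gives $Q_j(c_2)<c_2$ for all even $j\geq4$.

If $n\neq3$, let $c_1=\frac23z_4$. Then $\Lambda_4c_1^2/2\leq\frac{48}{225}<\frac13$, so $Q_4(c_1)>c_1$ by (\ref{e.Qlow}). Every even $j\geq6$ with $e_{j+1}>0$ has $z_j\leq\frac59z_4$. Indeed $z_6/z_4=5/(n+5)$, which settles $n\geq4$, while for $n=2$ we have $j\geq14$ and $z_j=1/(j+1)$. Since $nc_1^2/2<\frac1{50}$, line (\ref{e.Qup}) gives $Q_j(c_1)<c_1$ for these $j$. The exception is $l=5$.

If $n=3$, let $c_1=\frac1{22}$. We can ignore $j=4$, since $e_5=0$. By (\ref{e.Qlow}), $Q_6(c_1)<0$ and $Q_8(c_1)\geq\frac7{128}\cdot\frac{10}{11}>c_1$. For even $j\geq10$, (\ref{e.Qup}) gives $Q_j(c_1)\leq\frac{21}{512}\cdot\frac{100}{99}<c_1$. The exception is $l=9$.
\end{proof}

\subsection{Constructing the bodies}

A small continuous perturbation of the ball need not be convex. This does no harm, because (\ref{e.float}) makes sense for star-shaped sets near $B$, and always produces a convex set.

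From now on we take $c$ as the parameter, and $v_0$ and $L$ are the corresponding volume and operator. For a small continuous function $\phi$ on the sphere, let $K[\phi]$ be the star-shaped set with radial function $1+\phi$. Define $\Phi_c(\phi)$ by
\[
c^{-1}(K[\phi])_{v_0}=K[\Phi_c(\phi)].
\]

\begin{lemma}\label{l.linear}
Let $I\sbs(0,1)$ be a compact interval. For $c\in I$ and $\phi$ in a small ball about $0$ in $C(S^{n-1})$, the map $(c,\phi)\mapsto\Phi_c(\phi)$ is well defined and continuous, and its image is relatively compact. Moreover
\[
\norm{\Phi_c(\phi)-L\phi}_\infty=O(\norm\phi_\infty^2),
\]
with a constant depending only on $n$ and $I$.
\end{lemma}
\begin{proof}
All constants here may depend on $I$. Let $\ep=\norm\phi_\infty$. The volume of $K[\phi]\cap\{\ip xu\geq q\}$ is continuous in $(\phi,u,q)$. For $q$ near $I$ it decreases in $q$ at a rate bounded away from $0$, since $K[\phi]\supset(1-\ep)B$. So $q(u)$ is well defined and depends continuously on $c$, $\phi$ and $u$, and comparison with the balls $(1\pm\ep)B$ gives $q(u)=c+O(\ep)$. By (\ref{e.float}),
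\begin{equation}
c\,\bigl(1+\Phi_c(\phi)(\theta)\bigr)=\min_{\ip u\theta>0}\frac{q(u)}{\ip u\theta}.\label{e.min}
\end{equation}
This gives continuity. The sets $K[\Phi_c(\phi)]$ are convex and lie between $\frac12B$ and $2B$, so their radial functions are uniformly Lipschitz. This gives compactness.

In polar coordinates, the equation defining $q=q(u)$ reads
\[
nv_0=\int_{\ip\omega u>0}\Bigl((1+\phi(\omega))^n-\frac{q^n}{\ip\omega u^n}\Bigr)_+d\omega.
\]
The set where the bracket is positive differs from $\Sigma_u$ only within a band $\ip\omega u=c+O(\ep)$, and on this band the bracket is $O(\ep)$. Up to an error $O(\ep^2)$, we may therefore integrate the bracket itself over $\Sigma_u$. By (\ref{e.cone}) we get $\mu-1=L((1+\phi)^n)(u)-(q/c)^n+O(\ep^2)$, that is,
\[
q(u)=c\,(1+L\phi(u))+O(\ep^2).
\]

If $u$ and $\theta$ make the angle $\alpha$, the symmetric difference of $\Sigma_u$ and $\Sigma_\theta$ has area $O(\alpha)$, so $L\phi(u)-L\phi(\theta)=O(\ep\alpha)$. For $\alpha<\pi/2$ this gives
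\[
\frac{q(u)}{\cos\alpha}\geq q(u)+\frac{c\alpha^2}4\geq q(\theta)+\frac{c\alpha^2}4-O(\ep\alpha+\ep^2)\geq q(\theta)-O(\ep^2).
\]
Since $u=\theta$ is allowed in (\ref{e.min}), the minimum there is $q(\theta)+O(\ep^2)$, as required.
\end{proof}

\subsubsection*{Proof of Theorem \ref{t.deep}}

We use two standard properties of the Leray--Schauder degree \cite{Deimling}, in the manner of Krasnosel'ski\u\i's bifurcation theorem. First, if a compact homotopy $\Phi_c$ on a closed ball in a Banach space has no fixed point on the boundary, then the degree of $\mathrm{id}-\Phi_c$ on that ball is independent of $c$. Second, suppose a compact map $\Phi$ satisfies $\Phi(\phi)=L\phi+o(\norm\phi)$, where $L$ is a compact linear operator which does not have the eigenvalue $1$. Then the degree of $\mathrm{id}-\Phi$ on all small balls about $0$ is $(-1)^\nu$, where $\nu$ is the total algebraic multiplicity of the real eigenvalues of $L$ greater than $1$.

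Apply these to the space of continuous $\Gamma$-invariant functions on the sphere, which $\Phi_c$ preserves, with $c\in[c_1,c_2]$. The operator $L$ is compact, and it is self-adjoint on $L^2$. So its nonzero eigenvalues on this space are the nonzero $\lambda_l$, each counted $e_l$ times. We always have $\lambda_0=\mu>1$. By Lemmas \ref{l.cross} and \ref{l.linear}, the degree on a small ball is $+1$ for $c=c_1$ and $-1$ for $c=c_2$.

Consequently, for every small $\ep>0$ there are $c\in[c_1,c_2]$ and an invariant $\phi$ with $\norm\phi_\infty=\ep$ and $\Phi_c(\phi)=\phi$. The set $K=K[\phi]$ satisfies $K_{v_0}=cK$. In particular it is convex, and $F_\delta(K)=cK$ with $\delta=v_0/\abs K$, which is less than $\frac12$ for small $\ep$.

Suppose $K$ were an ellipsoid. Since $e_1=e_2=0$, it would be a ball about the origin, so $\phi$ would be the constant $\pm\ep$. Lemma \ref{l.linear} would give $(\mu-1)\ep=O(\ep^2)$, which is false for small $\ep$.\qed

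\vspace{1em}

The same calculation shows that, for a given $\delta$, there are no centrally symmetric examples close to the ball. For homotheties in the plane this is known from \cite{ANRSY}.

\begin{theorem}\label{t.sym}
For all $n\geq2$ and $0<\delta<\frac12$ there is an $\ep_1>0$ such that every centrally symmetric $\delta$-resilient body with $d(K)\leq\ep_1$ is an ellipsoid.
\end{theorem}
\begin{proof}
Suppose $\ep=d(K)>0$ is small. After an affine map, $K=K[\phi]$ with $\phi$ even, $\abs K=\abs B$ and $\norm\phi_\infty\leq\ep$. Since $\sum N_l\lambda_l^2$ is finite, Observation \ref{o.even} lets us fix $k=k(n,\delta)$ so that the sum of $N_l\abs{\lambda_l}^k$ over even $l\geq4$ is less than $\frac16$. Apply Lemma \ref{l.linear} $k$ times, rescaling to volume $\abs B$ after each step. A rescaling changes the radial function by a constant of size $O(\ep)$, up to an error $O(\ep^2)$. So a dilate of $F_\delta^k(K)$ has radial function $1+b+L^k\phi+O(\ep^2)$, where $b=O(\ep)$ is a constant. The terms of degree at most $2$ form the radial function of an ellipsoid, up to $O(\ep^2)$, and by (\ref{e.proj}) the others add up to at most $\ep/6$. Thus $d(F_\delta^k(K))\leq\ep/3+O(\ep^2)<d(K)$, contrary to Observation \ref{o.iterate}.
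\end{proof}

\section{Further Questions}

The threshold in Theorem \ref{t.shallow} comes from two compactness arguments, and we have no explicit value for it. The examples of Theorem \ref{t.deep} lie at the other end of the range: they have $c=O(n^{-2})$, so in high dimensions each cut removes almost half of the body. We do not know what happens in between.

\begin{question}
Does Theorem \ref{t.shallow} hold with a threshold independent of $n$?
\end{question}

For centrally symmetric bodies, Theorems \ref{t.shallow} and \ref{t.sym} leave open the possibility that no threshold is needed.

\begin{question}\label{q.sym}
If $K$ is centrally symmetric and homothetic to $F_\delta(K)$ for some $0<\delta<\frac12$, must $K$ be an ellipsoid?
\end{question}

\noindent As $\delta\to\frac12$, the condition in Question \ref{q.sym} formally becomes the requirement that $h(u)$ times the area of $K\cap u^\perp$ be constant. This is the hypothesis of the fifth problem of Busemann and Petty \cite{BP}.

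\end{document}
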